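\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[hmargin=1.3in, vmargin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\wri}{wr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\p}[1]{\medskip\noindent {\bf #1.}}

\title{Generating the Burau kernel at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brendle, Margalit, and Putman proved that the kernel of the Burau representation at $t=-1$ is generated by squares of Dehn twists. We describe the kernel at every other root of unity, up to finite index, once the number of strands is large compared to the order $d$ of the root. Powers of Dehn twists generate a subgroup of finite index in the kernel if and only if $d$ is even. When $d$ is odd, one further conjugacy class is enough. We also show that the index can be arbitrarily large.
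\end{abstract}

\maketitle

\section{Introduction}

Let $\zeta$ be a primitive $d$th root of unity and let $\beta_n : B_n \to \GL_n(\Z[\zeta])$ be the unreduced Burau representation evaluated at $t=\zeta$. This representation comes from the action of braids on the homology of a $d$-fold cyclic branched cover of the disk, so its kernel is a Torelli group for the curves $y^d=f(x)$. For $d=2$ and $n$ odd it is the hyperelliptic Torelli group.

We regard $B_n$ as the mapping class group of a disk with $n$ punctures in a row. Let $T_{[i,j]}$ be the Dehn twist about the round curve surrounding the punctures $i,\dots,j$, and let $T_k=T_{[1,k]}$. Two kinds of elements of $\ker\beta_n$ are easy to write down.
\begin{description}
\item[Twist powers] For $k\geq 2$, the matrix $\beta_n(T_k)$ has order $o(k)=d/\gcd(d,k)$ if $d \nmid k$, and infinite order otherwise. Let $\T$ be the normal closure of the $T_k^{o(k)}$ with $d\nmid k$. It is the group generated by all powers of Dehn twists that lie in $\ker\beta_n$.
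\item[The cabled commutator] The twists $T_{[1,2d]}$ and $T_{[d+1,3d]}$ act as commuting transvections, so $\gamma=[T_{[1,2d]},T_{[d+1,3d]}]$ lies in $\ker \beta_n$. For $d=2$ this is the symmetrized simply intersecting pair map of \cite{factor}.
\end{description}

The problem of finding generators for $\ker\beta_n$ goes back to Squier \cite{squier}, who conjectured that a power of a half-twist is a normal generator. That is false as stated (see \cite{dlugie}), but in every case computed so far it becomes true once twists about larger curves are allowed. For $d=2$, Brendle, Margalit, and Putman \cite{BMP} proved Hain's conjecture that $\ker\beta_n=\T$. For $d \geq 3$, Funar and Kohno \cite{FK} studied $n=3$, and Dlugie \cite{dlugie} corrected their statement and used complex hyperbolic orbifolds to settle nineteen cases with $4\leq n\leq 10$. We know of no description of the kernel for any $d\geq 3$ and large $n$. Related open problems are discussed in \cite[Section 3]{problems} and \cite[Section 11]{MW}.

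\p{Generators up to finite index} If $d$ is a power of a prime, let $p$ be that prime. Otherwise let $p=1$. Let $\Theta$ be the normal closure in $B_n$ of
\[ \gamma \qquad\text{and}\qquad T_k^{o(k)} \quad (2\leq k<2d,\ k\neq d). \]

\begin{thm}\label{thm:main}
Let $d\geq 3$ and $n\geq 40p^4d$. Then $\Theta$ has finite index in $\ker\beta_n$.
\end{thm}

The idea is to push a cluster of $d$ punctures around the others. Following Brendle and Margalit \cite{factor}, we identify the pushes that lie in $\ker\beta_n$ with the kernel of an explicit homomorphism on a free group, and we factor them by finding a presentation of the image. It follows that each pushing subgroup of $B_n/\Theta$ is represented faithfully by $\beta_n$. We use these subgroups to show that $\ker\beta_n/\Theta$ is nearly central, and we finish with a calculation in second cohomology.

\p{Dehn twists alone} The next theorem decides, up to finite index, at which roots of unity the analogue of Hain's conjecture holds.

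\begin{thm}\label{thm:parity}
Let $d\geq 3$. If $d$ is even and $n\geq 40p^4d$, then $\T$ has finite index in $\ker\beta_n$. If $d$ is odd and $n\geq 3d$, then $\T$ has infinite index in $\ker\beta_n$.
\end{thm}

For even $d$ we have $p\leq 2$, so the range is linear in $d$. In contrast with the case $d=2$, finite index cannot be improved to equality in either theorem.

\begin{thm}\label{thm:index}
Let $d=4\ell$, where $\ell\geq 7$ is a prime congruent to $3$ modulo $4$. Suppose that $n\geq 40d$ and $d\nmid n$. Then the index of $\T=\Theta$ in $\ker\beta_n$ exceeds $d^{3/2}/104$, and $B_n/\T$ is not residually finite.
\end{thm}

We do not determine the finite group $\ker\beta_n/\Theta$ for any $d \geq 3$, and we have not tried to optimize the bound on $n$.

\p{Borrowed ideas} Section~\ref{sec:push} adapts the method of \cite{factor,point} from $d=2$ to all $d$, and the even case of Theorem~\ref{thm:parity} is a cabling of a relation from \cite{factor}. The use of clusters of $d$ punctures to produce unipotent elements is due to Venkataramana \cite{venky}. The construction of canonical lifts in Section~\ref{sec:central} is modeled on van der Kallen's proof that $K_2$ is central \cite{vdk}. The rotation numbers in Section~\ref{sec:finite} are a form of the signature quasimorphisms of Gambaudo and Ghys \cite{GG}. The deep results that we quote are due to Venkataramana, Borel, and Deligne, and we state them where they are used.

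\section{The pushing subgroup}\label{sec:push}

In this section we show that every push of a cluster of $d$ punctures that lies in $\ker\beta_n$ already lies in $\Theta$.

\p{The setup} From now on $d\geq 3$. Galois conjugation does not change the kernel of $\beta=\beta_n$, so we take $\zeta=e^{2\pi i/d}$. Put $R=\Z[\zeta]$, $R_0=R\cap\R$, and $\varpi=1-\zeta$. Then $\varpi$ divides $d$ and $R/\varpi R\cong\Z/p\Z$. We write $[g,h]=ghg^{-1}h^{-1}$.

The braid group acts on the free group $F_n=\langle x_1,\dots,x_n\rangle$ by $\sigma_i(x_i)=x_ix_{i+1}x_i^{-1}$ and $\sigma_i(x_{i+1})=x_i$. Let $|g|$ be the exponent sum of $g \in F_n$, let $F_n^0$ be the subgroup where $d$ divides $|g|$, and let $c_k=x_1\cdots x_k$. Let $w_1,\dots,w_n$ be the basis of $R^n$, and define $\epsilon : F_n\to R^n$ by
\[ \epsilon(x_i)=w_i, \qquad \epsilon(gg')=\epsilon(g)+\zeta^{|g|}\epsilon(g'). \]
The Burau representation is given by $\beta(h)\epsilon(g)=\epsilon(h(g))$. Let $V_n$ be the span of the vectors $v_i=w_i-w_{i+1}$. Then $\epsilon$ restricts to a surjective homomorphism $F_n^0\to V_n$, under which conjugation by $x_i$ becomes multiplication by $\zeta$. The twist $T_k$ conjugates $x_1,\dots,x_k$ by $c_k$, so it sends $w_i$ to $\zeta^kw_i+\varpi\epsilon(c_k)$ for $i\leq k$. This gives the orders stated in the introduction.

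Define a skew-Hermitian form on $R^n$, linear in the first variable, by $\ip{w_i}{w_i}=0$ and $\ip{w_i}{w_j}=-\varpi$ for $i<j$. For $u=\sum u_iw_i$ we have
\begin{equation}\label{eq:form}
\ip{u}{v_j}=\varpi(u_j-\bar\zeta u_{j+1}), \qquad \beta(\sigma_j)u=u-\zeta\varpi^{-1}\ip{u}{v_j}v_j .
\end{equation}
Thus the form is invariant; it is a version of Squier's form \cite{squier}. The Gram determinant of $\varpi^{-1}\ip{\cdot}{\cdot}$ on $v_1,\dots,v_{k-1}$ is $1+\bar\zeta+\dots+\bar\zeta^{k-1}$.

A \emph{$k$-disk} is a subdisk containing $k$ punctures. It has the form $D=h([1,k])$ with $h \in B_n$. We write $T_D$ for the twist about its boundary and set $V_D=\beta(h)V_k$. Disjoint disks give orthogonal submodules. If $d\mid k$, then $e_D=\beta(h)\epsilon(c_k)$ is a vector in $V_D$ orthogonal to $V_D$. It is well defined up to a power of $\zeta$.

For an isotropic vector $e$, a vector $u\perp e$, and a scalar $\mu$, set
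\[ E(e,u,\mu)(x)=x+\ip{x}{e}u+\ip{x}{u}e+\mu\ip{x}{e}e . \]
When $\ip{\cdot}{e}\neq 0$, this is an isometry exactly when $\mu-\bar\mu=\ip{u}{u}$. We have
\begin{equation}\label{eq:heis}
E(e,u,\mu)E(e,u',\mu')=E(e,u+u',\mu+\mu'+\ip{u'}{u}).
\end{equation}
The commutator of these two maps is therefore $E(e,0,\nu+\bar\nu)$, where $\nu=\ip{u'}{u}$. For isotropic $u$ we abbreviate $E(e,u,0)$ to $E(e,u)$. Then $E(e,u)=E(u,e)$ and $E(\lambda e,u)=E(e,\bar\lambda u)$. If $D$ is a $k$-disk with $d\mid k$, then $\beta(T_D)=E(e_D,0,1)$.

\p{Frames and loops} A \emph{frame} in $F_m$ is a sequence $(h(x_1),\dots,h(x_r))$ with $h\in B_m$. Replacing consecutive terms $a,a'$ by $aa'a^{-1},a$, or the reverse, turns frames into frames. It follows that a subsequence of a frame is a frame. A \emph{$k$-loop} is the product of a frame of length $k$, that is, a positively oriented simple loop around $k$ punctures. If we cut a frame into consecutive pieces of lengths $k_1,\dots,k_r$ and multiply out each piece, we obtain a \emph{$(k_1,\dots,k_r)$-chain}.

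\p{The push map} Let $b$ be the round disk containing the last $d$ punctures. Let $m=n-d$ and $e=e_b=\epsilon(x_{m+1}\cdots x_n)$. Pushing $b$ around the other punctures, without rotating it, gives an injective anti-homomorphism
\[ P : F_m\times\langle z\rangle\to B_n, \qquad P(z)=T_b ; \]
see \cite[Section 4.2]{primer}. If $x$ is a $k$-loop around the disk $a$, and $a\cup b$ is the corresponding band sum, then
\begin{equation}\label{eq:push}
P(xz)=T_{a\cup b}T_a^{-1}.
\end{equation}
The image $\Pi_b$ of $P$ is normal in the stabilizer of $b$. By conjugation we obtain a group $\Pi_c$ for every $d$-disk $c$.

Let $y_b=x_{m+1}\cdots x_n$. For $g \in F_m$, the braid $P(g)$ fixes $x_1,\dots,x_m$ modulo the normal closure of $y_b$. It conjugates $x_{m+1},\dots,x_n$ by a word in $x_1,\dots,x_m,y_b$ that reduces to $g$ when $y_b$ is deleted. So $\beta P(g)e=\zeta^{|g|}e$. For $g\in F_m^0$ it follows that $\beta P(g)$ sends $w_i$ to $w_i+\varpi(\epsilon(g)+\mu e)$ for $i>m$, and into $w_i+Re$ for $i\leq m$. Invariance of the form determines the remaining coefficients, and we find
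\begin{equation}\label{eq:action}
\beta P(g)=E(e,\epsilon(g),\mu) \quad\text{for some } \mu\in R \qquad (g\in F_m^0).
\end{equation}
If $a$ is a $d$-disk disjoint from $b$, then for a suitable choice of $e_a$,
\begin{equation}\label{eq:sym}
T_{a\cup b}T_a^{-1}T_b^{-1}\in\Pi_a\cap\Pi_b \quad\text{has image}\quad E(e_b,e_a).
\end{equation}

Three disjoint disks in a row determine a cabling homomorphism from the pure braid group $PB_3$ to $B_n$. Any two of the three standard generators of $PB_3$ generate it modulo its center. So if two of them commute in a quotient of $B_n$, the whole cabled $PB_3$ is abelian there. For example, if $(y,y')$ is a $(d,d)$-chain, then $P([y,y'])$ and $\gamma$ have the same normal closure.

\begin{lem}\label{lem:support}
Let $c$ be a $d$-disk and let $D$ be empty or a disk disjoint from $c$. Assume that at least three punctures lie outside both. If $u\in V_n$ is isotropic and orthogonal to $V_c+V_D$, then $E(e_c,u)$ is the image of an element of $\Pi_c$ supported outside $D$.
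\end{lem}

\begin{proof}
We may take $c=b$ and $D=[1,k]$. By \eqref{eq:form} we have $u=u'+\lambda e$, where $u'\in V_m$ is a combination of $\epsilon(c_k),w_{k+1},\dots,w_m$. Hence $u'=\epsilon(g)$ for some $g\in F_m^0\cap\langle c_k,x_{k+1},\dots,x_m\rangle$. The braid $P(g)$ is supported outside $D$. Since $u'$ is isotropic, its image is $E(e,u',\mu)$ with $\mu\in R_0$. We want $E(e,u)=E(e,u',\lambda+\bar\lambda)$. The twist $T_b$ and the commutators of pushes around the punctures $m-2,m-1,m$ allow us to change $\mu$ by any element of $\Z+\{\nu+\bar\nu : \nu\in\varpi R\}$. This group contains $1$ and each $\zeta^j+\bar\zeta^j-2$, so it is $R_0$.
\end{proof}

\p{Commuting loops} We need two facts about free groups.

\begin{lem}\label{lem:loops}
If $m\geq d+1$, then $F_m^0$ is generated by $d$-loops.
\end{lem}

\begin{proof}
Let $H$ be the group generated by the $d$-loops, and let $(x,x')$ be a frame. Extend it on the right by $d-1$ terms with product $u$. Then $xu$ and $x'u$ are $d$-loops, so $xx'^{-1}\in H$. Extending on the left gives $x^{-1}x'\in H$. Put $c=xx'$. The same conclusions apply to each frame $(c^sxc^{-s},c^sx'c^{-s})$. Therefore right multiplication by either $x$ or $x'$ sends $Hc^s$ to $Hc^sx$ and $Hc^sx$ to $Hc^{s+1}$. So $x^sx'^{-s}\in H$ for all $s$. The elements $x_i^sx_{i+1}^{-s}$ generate the subgroup of exponent sum zero, and $H$ contains an element of exponent sum $d$.
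\end{proof}

Given a quotient of $F_m$ and a frame $(x,x')$, let $A(x,x')$ denote the image of the subgroup of exponent sum zero in $\langle x,x'\rangle$. It is generated by the $x^sx'^{-s}$ and normalized by $x$ and $x'$.

\begin{lem}\label{lem:nil}
Let $m\geq 2d+2$. Consider a quotient of $F_m$ in which each $x_i^d$ is central and $[y,y']=1$ for every $(d,d)$-chain $(y,y')$. Then the image $A$ of $F_m^0$ is nilpotent of class at most two. Moreover, $A(x_1,x_2)$ commutes with $x_1x_2x_m^{-2}$ and with $A(x_j,x_{j+1})$ for $j\geq 3$.
\end{lem}

\begin{proof}
The hypotheses are invariant under $B_m$, so a statement proved for one frame holds for all frames of the same length. For an interval $I$, let $A_I$ be the image of $F_m^0\cap\langle x_i : i\in I\rangle$. It is generated by the $A(x_j,x_{j+1})$ with $j,j+1\in I$ and a central element.

\emph{Step 1.} By Lemma~\ref{lem:loops}, the groups $A_{[1,d+1]}$ and $A_{[d+2,2d+2]}$ commute. So $A(a,a')$ commutes with $A(b,b')$ whenever $(a,a',b,b')$ is a frame. In particular $A_I$ and $A_{I'}$ commute when $I$ and $I'$ are disjoint. If instead $(a,b,b',a')$ is a frame, then so is $(aba^{-1},ab'a^{-1},a,a')$. Since $a$ normalizes $A(a,a')$, we again find that $A(a,a')$ commutes with $A(b,b')$.

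\emph{Step 2.} Every $d$-loop $y$ in $F_{2d}$ belongs to a chain $(y,y')$ with $yy'=c_{2d}$. By Lemma~\ref{lem:loops}, the element $c_{2d}$ centralizes $A_{[1,2d]}$. For $2\leq k\leq 2d$ we have $c_kx_m^{-k}\in c_{2d}A_{[k+1,m]}$, so $c_kx_m^{-k}$ centralizes $A_{[1,k]}$. The case $k=2$ completes the proof of the last assertion. Since $c_k$ normalizes $A_{[1,k]}$, the conjugate $x_m^{-k}c_k$ also centralizes $A_{[1,k]}$.

\emph{Step 3.} Fix integers $s,s'$, and for $1<i<j$ consider
\[ g=[x_1^sx_i^{-s},\,x_1^{s'}x_j^{-s'}]. \]
Replacing $i$ by another index in $(1,j)$ multiplies the first entry on the right by an element that commutes with the second entry, by Step 1. The same holds for replacing $j$ by another index greater than $i$. So $g$ does not depend on $i$ and $j$. Choosing them outside $\{k,k+1\}$ shows that $g$ commutes with $A(x_k,x_{k+1})$ for each $k\geq 2$. Thus $g$ centralizes $A_{[2,m]}$.

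Since $g\in A_{[1,3]}$, Step 2 shows that $g$ commutes with $x_m^{-k}c_k$ for $3\leq k\leq d+2$. This element lies in $x_m^{-k}x_1x_m^{k-1}A_{[2,m]}$. By the Reidemeister--Schreier method, these $d$ elements and $A_{[2,m]}$ generate $A$. So $g$ is central in $A$.

We have shown that $A(x,a)$ and $A(x,a')$ commute modulo the center of $A$ for every frame $(x,a,a')$. Applied to $(x_2,x_2^{-1}x_1x_2,x_3)$, this gives the same for $A(x_1,x_2)$ and $A(x_2,x_3)$. Finally, $A(x_1,x_2)$ lies in the group generated by $A(x_1,x_3)$ and $A(x_2,x_3)$, so it is abelian modulo the center. Hence all the generators of $A$ commute modulo the center.
\end{proof}

\p{The kernel on the pushing subgroup} Let $N$ be the normal subgroup of $F_m\times\langle z\rangle$ generated by
\[ (xz)^{o(k)} \quad (x \text{ a $k$-loop},\ 1\leq k<d) \qquad\text{and}\qquad [y,y'] \quad ((y,y') \text{ a $(d,d)$-chain}). \]
It is invariant under $B_m$, and $P(N)\subseteq\Theta$ by \eqref{eq:push}.

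\begin{prop}\label{prop:push}
If $m\geq 2d+2$, then $\ker(\beta P)=N$. In particular $\Pi_c\cap\ker\beta\subseteq\Theta$ for every $d$-disk $c$.
\end{prop}

\begin{proof}
We have $N\subseteq\ker(\beta P)\subseteq F_m^0\times\langle z\rangle$. Let $A=(F_m^0\times\langle z\rangle)/N$. We must show that $\beta P$ is injective on $A$. Since $x_i^d=z^{-d}$ modulo $N$, Lemma~\ref{lem:nil} applies, and $[A,A]$ is central in $A$.

\emph{The abelianization.} Define $\epsilon$ over $\Z[t]/(t^d-1)$ instead of $R$. It then identifies the abelianization of $F_m^0$ with the module spanned by the $v_i$ and by $\xi=(1+t+\dots+t^{d-1})w_1$. Put $\nu_k=\sum_{j=0}^{o(k)-1}t^{jk}$. For $1\leq k<d$, the $k$-loop $x_{i_1}\cdots x_{i_k}$ with $i_1<\dots<i_k$ gives the relation
\[ \nu_k\textstyle\sum_{j}t^{j-1}w_{i_j}+o(k)z=0 \]
in $A^{ab}$. Varying $i_k$ and using the action of $B_m$, we get $\nu_kv_i=0$ for all $i$. The polynomials $\nu_{d/q}$, for $q$ a prime divisor of $d$, generate the ideal of the cyclotomic polynomial $\Phi_d$ \cite{debruijn}. So $\Phi_d(t)v_i=0$. The displayed relation now reads $(k\,o(k)/d)\xi+o(k)z=0$. The case $k=1$ gives $\xi=-dz$, and so $(k-1)o(k)z=0$. The case $k=2$ gives $dz=0$, and then $k=d/q$ gives $qz=0$. We conclude that $z^p\in[A,A]$ and that the kernel of $\epsilon : A\to V_m$ is the central subgroup $\langle z\rangle[A,A]$.

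\emph{The commutator subgroup.} Commutators induce an alternating biadditive map $\omega : V_m\times V_m\to[A,A]$, whose target we write additively. The centralizer of $A(x_1,x_2)$ in $A$ is normalized by $x_1$, so its image in $V_m$ is an $R$-submodule. By Lemma~\ref{lem:nil} this submodule contains $w_1+\zeta w_2-(1+\zeta)w_m$ and the $v_j$ with $j\geq 3$. These vectors span $v_1^\perp$ by \eqref{eq:form}. Therefore $\omega(Rv,v^\perp)=0$ for each $v$ in the $B_m$-orbit of $v_1$. This orbit contains $v_i$, $v_i+v_{i+1}$, and $v_i+\zeta v_{i+1}$.

Taking $v=v_i$, we can write $\omega(\lambda v_i,u)=f_i(\lambda,\ip{u}{v_i})$ with $f_i$ biadditive. The pair $(\ip{u}{v_i},\ip{u}{v_{i+1}})$ takes every value in $\varpi R\times\varpi R$. So $v=v_i+v_{i+1}$ gives $f_i=f_{i+1}$, and $v=v_i+\zeta v_{i+1}$ gives $f_i(\zeta\lambda,\zeta\nu)=f_i(\lambda,\nu)$. Setting $\phi=f_1(1,\cdot)$, we obtain
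\[ \omega(v,u)=\phi(\ip{u}{v}) \qquad (u,v\in V_m). \]
The additive map $\phi : \varpi R\to[A,A]$ is onto, and $\phi(\bar\nu)=\phi(\nu)$ because $\omega$ is alternating.

\emph{Injectivity.} By \eqref{eq:action}, an element of $A$ killed by $\beta P$ has the form $z^j\phi(\nu)$. By \eqref{eq:heis} its image is $E(e,0,j\pm(\nu+\bar\nu))$. Hence $j\in\varpi R\cap\Z=p\Z$, and so we may assume $j=0$. Then $\nu+\bar\nu=0$. Since $R=R_0\oplus R_0\zeta$, we have $\nu=r(\zeta-\bar\zeta)$ with $r\in R_0$. This equals $\nu'-\bar\nu'$ for $\nu'=-r\varpi$, so $\phi(\nu)=0$.
\end{proof}

By \eqref{eq:push} and the proposition, $T_{k+d}^{o(k)}T_k^{-o(k)}\in\Theta$ whenever $d\nmid k$ and $k\leq m$. By induction, $\T\subseteq\Theta$ for $n\geq 3d+2$.

\section{Centrality}\label{sec:central}

In this section we assume $n\geq 36p^4d$. Let $Q=B_n/\Theta$ and $K=\ker\beta/\Theta$. Our goal is the following.

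\begin{prop}\label{prop:central}
There is a normal subgroup $M$ of finite index in $Q$ such that $M^{ab}$ is finite and $[[K,M],M]=1$.
\end{prop}

\p{Handles and basic elements} Let $U_c$ be the image of $\Pi_c$ in $Q$. By Proposition~\ref{prop:push}, an element of $U_c$ is determined by its image under $\beta$. If $e$ is a unit multiple of $e_c$ and $u\in V_n$ is isotropic and orthogonal to $V_c$, Lemma~\ref{lem:support} gives a unique element $X_c(e,u)\in U_c$ with image $E(e,u)$. Let $\Fix(D)$ be the image in $Q$ of the group of braids supported outside the disk $D$. It normalizes $U_c$ for each $c\subseteq D$.

A \emph{handle} consists of $d$-disks $c,c'$, a choice of $e=e_c$, and a unit multiple $e'$ of $e_{c'}$ with $\ip{e'}{e}=\varpi$. Every $(d+1)$-disk contains a handle, since the disks $[1,d]$ and $[2,d+1]$ have $\ip{e_{c'}}{e_c}=-\bar\zeta\varpi$. Let $u,v\in V_n$ be isotropic, orthogonal to each other, and orthogonal to $V_c+V_{c'}$. Define
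\[ Y(u,v)=[X_c(e,u),X_{c'}(e',v)]. \]
The map $E(e,u)$ fixes $v$ and sends $e'$ to $e'+\varpi u$. Therefore
\begin{equation}\label{eq:Y}
\beta(Y(u,v))=E(\varpi u,v).
\end{equation}

A \emph{basic element} is one of the form $X_b(e_b,\varpi v)$, where $b,b'$ are any two disjoint $d$-disks and $v$ lies in $Re_b$ or in $Re_{b'}$. Let $M$ be the normal subgroup of $Q$ that these generate.

\begin{lem}\label{lem:basic}
Let $g$ be a basic element associated to $b$ and $b'$, and choose a handle in a $(d+1)$-disk disjoint from both. Then $g=Y(u,v)$ for some $u$ and $v$. Moreover $g^{s^2}=[X_c(e,u)^s,X_{c'}(e',v)^s]$ for all integers $s$.
\end{lem}

\begin{proof}
By \eqref{eq:sym}, there is a choice of $u=e_b$ with $X_c(e,u)\in U_b$. Choose $v$ in $Re_b$ or $Re_{b'}$ so that $\beta(g)=E(\varpi u,v)$. By Lemma~\ref{lem:support}, the element $X_{c'}(e',v)$ lies in $\Fix(b)$, and so it normalizes $U_b$. Both sides of each asserted equality thus lie in $U_b$. They have the same image by \eqref{eq:Y}.
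\end{proof}

\begin{lem}\label{lem:M}
The groups $Q/M$ and $M^{ab}$ are finite.
\end{lem}

\begin{proof}
Since $\varpi\mid d$, the element $T_b^{2d}=X_b(e_b,de_b)$ lies in $M$. Next let $(x,y)$ be a $(1,d)$-chain, where $y$ surrounds $b'$. The push $P(x)$ multiplies $e_b$ by $\zeta$ and fixes $e_{b'}$. By \eqref{eq:sym}, the element $[P(x),P(y)]$ of $U_b$ has image $E(-\varpi e_b,e_{b'})$, so it is basic. Thus a cabled $PB_3$ with disks of sizes $1,d,d$ is abelian in $Q/M$.

Now consider the image in $Q/M$ of the group $F_{n-1}$ of pushes of a single puncture. We have just seen that the two members of any $(d,d)$-chain commute there. Also $x_i^d=1$, because $T_2^d\in\Theta$. By Lemma~\ref{lem:nil}, the image of $F_{n-1}^0$ is nilpotent. It is finitely generated, and by Lemma~\ref{lem:loops} it is generated by conjugates of $T_{d+1}T_d^{-1}$, which have finite order. So the image of $F_{n-1}$ is finite. By Artin's combing, $PB_n$ is a product of $n-1$ subgroups, each conjugate to a subgroup of $F_{n-1}$. Hence $Q/M$ is finite.

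In particular $M$ is finitely generated. Lemma~\ref{lem:basic} with $s=|Q/M|$ shows that each basic element has finite order in $M^{ab}$.
\end{proof}

\p{Elements that miss a disk} Call a disk \emph{large} if it contains exactly $3d+1$ punctures.

\begin{lem}\label{lem:fix}
If $D$ is large, then $K\cap\Fix(D)$ centralizes $M$.
\end{lem}

\begin{proof}
Let $H\leq Q$ be generated by the braids supported in $D$ and by the $U_c$ with $c\subseteq D$. An element of $K\cap\Fix(D)$ commutes with the former. It normalizes each such $U_c$, and centralizes it because $\beta$ is injective on $U_c$. So it suffices to prove that $M\subseteq H$.

We first show that $PB_n$ normalizes $H$. We may assume that $D=[j+1,n]$. Then $H$ is generated by the $\sigma_i$ with $i>j$ and by $U_b$, where $b$ contains the last $d$ punctures. The group $PB_n$ lies in the subgroup generated by $\sigma_j^2$ and the $\sigma_i$ with $i\neq j$. The latter normalize $H$. The element $\sigma_j^2$ has finite order, normalizes $U_b$, and commutes with $\sigma_i$ for $i\geq j+2$. So we only need $\sigma_j^2\sigma_{j+1}\sigma_j^{-2}\in H$. For $i>j$ let
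\[ \alpha_i=(\sigma_{i-1}\cdots\sigma_{j+1})\sigma_j^2(\sigma_{i-1}\cdots\sigma_{j+1})^{-1}. \]
The product $\alpha=\alpha_{j+1}\alpha_{j+3}\alpha_{j+4}\cdots\alpha_{j+d+1}$ pushes the puncture $j$ around a $d$-disk $c\subseteq D$. It is also the push of $c$ around that puncture, so $\alpha\in H$. Since $\sigma_{j+1}$ commutes with $\alpha_i$ for $i\geq j+3$, we get $\sigma_j^2\sigma_{j+1}\sigma_j^{-2}=\alpha\sigma_{j+1}\alpha^{-1}\in H$.

Now take a basic element associated to $b$ and $b'$, which are again arbitrary. There is a $(d+1)$-disk $D'\subseteq D$ containing none of their punctures. After conjugating by a pure braid, we may assume that $b$ and $b'$ are disjoint from $D'$. The basic element then lies in $H$ by Lemma~\ref{lem:basic}.
\end{proof}

\p{Finding an orthogonal disk} The next lemma is applied inside subdisks, so we denote its number of punctures by $s$.

\begin{lem}\label{lem:clear}
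Let $k>1$ with $k\equiv 1 \pmod d$, let $s\geq p^2k+2d+2$, and let $f : V_s\to R$ be linear. Then the disk with $s$ punctures contains a $k$-disk $D$ with $f(V_D)=0$.
\end{lem}

\begin{proof}
We are free to replace $f$ by $f\circ\beta(h)$ for $h\in B_s$. Fix handles in two disjoint $(d+1)$-disks, with vectors $e_1,e_1'$ and $e_2,e_2'$. Let $\Delta$ be a disk that is disjoint from both and contains the remaining punctures. Choose $f$ in its orbit so that the ideal $I=(f(e_1),f(e_2))$ is maximal among those that occur.

Let $a\subseteq\Delta$ be a $d$-disk. By Lemma~\ref{lem:support}, the maps $E(e_i',\lambda e_a)$ come from braids. They allow us to add any multiple of $\varpi f(e_a)$ to either one of $f(e_1),f(e_2)$ while fixing the other. In a Dedekind domain, if $r_2\neq 0$ then $(r_1,r_2,r_3)=(r_1+\lambda r_3,r_2)$ for some $\lambda$, by the Chinese remainder theorem. So we can replace $I$ by $I+\varpi f(e_a)R$; this is also clear when $I=0$. By maximality, $\varpi f(e_a)\in I$. The vectors $e_a$ span $V_\Delta$ by Lemma~\ref{lem:loops}, and hence $f(V_\Delta)\subseteq\varpi^{-1}I$.

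The group $\varpi^{-1}I/\varpi I$ has at most $p^2$ elements. Fix a puncture $i_0$ in $\Delta$, which we take to be round. By the pigeonhole principle there are $k$ punctures $i$ in $\Delta$ for which the values $f(w_i-w_{i_0})$ agree modulo $\varpi I$. The corresponding $x_i$ form a frame, and so they determine a $k$-disk $D\subseteq\Delta$ with $f(V_D)\subseteq\varpi I$. The form $\varpi^{-1}\ip{\cdot}{\cdot}$ is unimodular on $V_D$, since $k\equiv 1 \pmod d$. Thus there are $u_1,u_2\in V_D$ with
\[ f(x)=-\ip{x}{u_1}f(e_1)-\ip{x}{u_2}f(e_2) \qquad (x\in V_D). \]
By \eqref{eq:action}, some braid $h$ has image $E(e_1,u_1,\mu_1)E(e_2,u_2,\mu_2)$. It sends $x\in V_D$ to $x+\ip{x}{u_1}e_1+\ip{x}{u_2}e_2$. So $f$ vanishes on $V_{h(D)}$.
\end{proof}

There is a $k\equiv 1\pmod d$ with $p^2(3d+1)+2d+2\leq k\leq 7p^2d$. Applying the lemma first with this $k$ and then with $3d+1$ gives the following statement:
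\begin{itemize}
\item[($*$)] For any $u,v\in V_n$, every disk with $10p^4d$ punctures contains a large disk $D$ with $V_D$ orthogonal to $u$ and $v$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:central}]
Let $K_0$ be the normal subgroup generated by the groups $K\cap\Fix(D)$ with $D$ large. By Lemmas~\ref{lem:M} and~\ref{lem:fix}, it is enough to show that $[K,M]\subseteq K_0$.

Fix three disjoint round disks, each with $10p^4d$ punctures, and call them \emph{blocks}. Let $u,v\in V_n$ be isotropic and orthogonal to each other. By ($*$), each block contains a handle for which $Y(u,v)$ is defined. We claim that the class of $Y(u,v)$ in $Q/K_0$ depends neither on the block nor on the handle in it. Indeed, given two such handles, there is a block containing neither. In that block choose a large disk $D$ as in ($*$). By Lemma~\ref{lem:support}, both versions of $Y(u,v)$ lie in $\Fix(D)$. By \eqref{eq:Y} they differ by an element of $K\cap\Fix(D)$, which proves the claim.

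Each $\sigma_i$ is disjoint from some block. Using a handle in that block, we see that the identity
\[ h\,Y(u,v)\,h^{-1}=Y(\beta(h)u,\beta(h)v) \]
holds in $Q/K_0$ for $h=\sigma_i$ and all $u,v$. It therefore holds for all $h\in B_n$. So $K$ centralizes every $Y(u,v)$ modulo $K_0$. By Lemma~\ref{lem:basic}, each basic element is conjugate to one of these.
\end{proof}

\section{Finiteness}\label{sec:finite}

We now prove Theorem~\ref{thm:main}. The remaining task is to rule out infinite central extensions of the image of $\beta$.

\p{Rotation numbers} For $g$ in $U=U(q_+,q_-)$, the $q_-\times q_-$ block $g_-$ is invertible. The pairs $(g,s)$ with $s$ real and $\det g_-\in e^{2\pi is}\R_{>0}$ form a covering group $\widetilde U$, which is a central extension of $U$ by $\Z$. The function $s$ is a continuous quasimorphism on $\widetilde U$, and we denote its homogenization by $\rot$; compare \cite{BG}. The function $\rot$ is continuous and conjugation invariant, and it agrees with $s$ over $U(q_+)\times U(q_-)$. Multiplication by the central element $j \in \Z$ adds $j$ to it. It is compatible with the standard inclusions of unitary groups.

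For $0<\theta<1/2$, replace $\zeta$ by $e^{2\pi i\theta}$ in the definitions of $V_n$, $\beta$, and the form. After division by $-2i\sin\pi\theta$ the form is Hermitian, each $v_i$ is positive, and the Gram matrix has eigenvalues $2\cos\pi\theta-2\cos(\pi a/n)$ for $0<a<n$. If $n\theta\notin\Z$, the form is nondegenerate with $q_-=\lfloor n\theta\rfloor$.

Each $\sigma_i$ acts as a complex reflection in a positive vector, so it has a unique lift to $\widetilde U$ with $\rot=0$. These lifts are compatible with conjugation, and hence they satisfy the braid relations. We obtain a homomorphism $B_n\to\widetilde U$. Let $r_\theta : B_n\to\R$ be its composition with $\rot$.

The value of $r_\theta$ on a given braid does not change when we increase $n$, subject to $n\theta\notin\Z$. Near any $\theta$ we can use a single such $n$. So $r_\theta(h)$ is defined and continuous on the whole interval $0<\theta<1/2$.

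If $k\theta\notin\Z$, then $T_k$ acts on $V_k$ by the scalar $e^{2\pi ik\theta}$, and so $r_\theta(T_k)\equiv k\theta\lfloor k\theta\rfloor \pmod\Z$. For small $\theta$ the form on $V_k$ is definite and $r_\theta(T_k)=0$. By continuity,
\begin{equation}\label{eq:rot}
r_\theta(T_k)=\sum_{0<a<k\theta}(k\theta-a)=\tfrac12\bigl(k^2\theta^2-k\theta-\varphi(k\theta)\bigr),
\end{equation}
where $\varphi$ is the periodic function
\begin{equation}\label{eq:fourier}
\varphi(x)=\{x\}^2-\{x\}=-\frac16+\frac1{\pi^2}\sum_{a\geq 1}\frac{\cos 2\pi ax}{a^2}.
\end{equation}

Let $J$ be the set of integers $j$ prime to $d$ with $0<j<d/2$, and write $r_j$ for $r_{j/d}$. Let $\wri : B_n\to\Z$ be the exponent sum, so that $\wri(T_k)=k(k-1)$. The $r_j$ restrict to conjugation invariant homomorphisms $\ker\beta\to\Z$.

\begin{lem}\label{lem:indep}
If $n\geq 2d+1$, the restrictions to $\T$ of $\wri$ and the $r_j$, $j\in J$, are linearly independent over $\R$.
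\end{lem}

\begin{proof}
Suppose that $s_0\wri+\sum s_jr_j$ vanishes on $\T$. By homogeneity it vanishes on $T_k$ for $d\nmid k$. By \eqref{eq:rot}, for these $k$ the periodic function $\sum s_j\varphi(kj/d)$ agrees with a polynomial in $k$ of degree at most two without constant term. The values $k=1,d+1,2d+1$ show that the polynomial is zero. Since $\varphi(0)=0$, we get $\sum s_j\varphi(kj/d)=0$ for all integers $k$.

Choose $j_0\in J$ with $|s_{j_0}|$ maximal, and take the Fourier coefficient at $j_0$ of this function on $\Z/d\Z$. By \eqref{eq:fourier},
\[ \sum_{j\in J}s_j\sum_{a\geq 1,\ aj\equiv\pm j_0}a^{-2}=0 . \]
The term $a=1$ contributes $s_{j_0}$, and each $a\geq 2$ occurs for at most one $j$. Hence $|s_{j_0}|\leq(\pi^2/6-1)|s_{j_0}|$. So all the $s_j$ with $j\in J$ vanish, and then so does $s_0$.
\end{proof}

\p{The case $d\nmid n$} We assume only that $n\geq 36p^4d$. Over $\Q(\zeta)$, the representation $\beta$ is the sum of $V_n$ and the line spanned by the fixed vector $\epsilon(c_n)$. So we may regard $\Gamma=\beta(B_n)$ as a subgroup of the unitary group of $V_n$. We use two theorems.
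\begin{itemize}
\item (Venkataramana \cite{venky}.) If $d\geq 3$, $n>2d$, and $d\nmid n$, then $\Gamma$ has finite index in the group of $R$-linear isometries of $V_n$.
\item (Borel \cite{borel}.) Let $\Lambda$ be an arithmetic subgroup of an almost simple $\Q$-group $\mathbf G$ with $\mathbf G(\R)$ connected. For $i<\frac14\operatorname{rank}_\Q\mathbf G$, the group $H^i(\Lambda;\R)$ is isomorphic to the space of invariant $i$-forms on the symmetric space.
\end{itemize}
We apply the second to the restriction of scalars of $\SU(V_n)$. Its $\Q$-rank is at least $36$, because disjoint $d$-disks give independent orthogonal isotropic vectors. Its symmetric space is a product of $|J|$ irreducible Hermitian symmetric spaces.

Let $M$ be as in Proposition~\ref{prop:central} and let $\Gamma_M=\beta(M)$. The determinant has finite image on $\Gamma$, so $\Gamma_M\cap\SU(V_n)$ is arithmetic and has finite index in $\Gamma_M$. Therefore $\Gamma_M$ is finitely presented and $\dim H^2(\Gamma_M;\R)\leq|J|$.

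For $j\in J$ the extension $\widetilde U$ defines a class $\kappa_j\in H^2(\Gamma;\R)$. It is represented by a normalized cocycle whose pullback to $B_n$ is the coboundary of $r_j$. Suppose that $\sum s_j\kappa_j$ pulls back to zero in $H^2(Q;\R)$. Then $\sum s_jr_j$ is the sum of a homomorphism $B_n\to\R$ and a function on $Q$ vanishing at the identity. So it agrees on $\Theta$ with a multiple of $\wri$, and Lemma~\ref{lem:indep} shows that all $s_j$ vanish. By the transfer, the $\kappa_j$ remain independent in $H^2(M;\R)$. It follows that $H^2(\Gamma_M;\R)\to H^2(M;\R)$ is injective.

Let $L=K\cap M$, and consider the exact sequence
\[ H^1(M;\R)\to\Hom(L/[L,M],\R)\to H^2(\Gamma_M;\R)\to H^2(M;\R). \]
The first term is zero and the last map is injective, so the second term is zero. The abelian group $L/[L,M]$ is finitely generated, because $M$ is finitely generated and $\Gamma_M$ is finitely presented. Hence it is finite. Since $[L,M]$ is central in $M$, commutators define a surjection $L/[L,M]\otimes M^{ab}\to[L,M]$. Thus $[L,M]$ is finite. We conclude that $L$ is finite, and so is $K$.

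\p{The case $d\mid n$} Now let $n\geq 40p^4d$, so that the previous case applies to $n-1$. View the punctured disk as a sphere with $n$ punctures and a hole, and place the last puncture at infinity. Pushing the hole gives an anti-homomorphism $P' : F_{n-1}\times\langle z\rangle\to PB_n$ with $P'(z)=T_n$. Its image is the kernel of the map to the mapping class group of the punctured sphere \cite[Section 4.2]{primer}.

Let $e=\epsilon(c_n)$, so that $V_n=V_{n-1}\oplus Re$. The braid $P'(g)$ acts on $F_n/\langle\langle c_n\rangle\rangle\cong F_{n-1}$ as conjugation by $g^{-1}$. It therefore acts on $V_n/Re$ by the scalar $\zeta^{-|g|}$. For $g\in F_{n-1}^0$, it sends $x$ to $x-\ip{x}{e}\epsilon(g)$ modulo $Re$, and invariance of the form gives $\beta P'(g)=E(e,-\epsilon(g),\mu)$ for some $\mu\in\Q(\zeta)$.

Define $N$ as before, with $m=n-1$. We claim that $P'(N)\subseteq\Theta$. Formula \eqref{eq:push} holds for $P'$, with $T_{a\cup b}$ now conjugate to $T_{n-k}$. Since $o(n-k)=o(k)$, the power relators map into $\T$. A commutator relator maps into the commutator subgroup of a cabled $PB_3$ with disks of sizes $d,d,n-2d$. The pushes of the first disk around the other two have commuting images under $\beta$, so they commute in $Q$ by Proposition~\ref{prop:push}. This proves the claim. The proof of Proposition~\ref{prop:push} is insensitive to the sign of $\epsilon(g)$ in \eqref{eq:action} and to the value of $\mu$. It therefore gives $\ker(\beta P')=N$.

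Let $h\in PB_n\cap\ker\beta_n$. Since $PB_{n-1}$ surjects onto the pure mapping class group of the sphere with $n$ punctures, we have $h=h'h''$ with $h'$ in the image of $P'$ and $h''\in PB_{n-1}$. The twist $T_{n-1}$ lies in both groups and acts on $V_{n-1}$ by $\zeta^{-1}$. So we may arrange that $h'$ acts trivially on $V_n/Re$. Then $h''$ acts trivially on $V_{n-1}$, and hence $h''\in\ker\beta_{n-1}\subseteq\ker\beta_n$. It follows that $h'\in P'(N)\subseteq\Theta$. Thus $PB_n\cap\ker\beta_n\subseteq\Theta\cdot\ker\beta_{n-1}$, and $K$ is finite by the previous case. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Applications}\label{sec:app}

In this section we prove Theorems~\ref{thm:parity} and~\ref{thm:index}.

\subsection{Factoring the commutator in even order}

Let $d=2k$. By Theorem~\ref{thm:main}, the first half of Theorem~\ref{thm:parity} will follow once we show that $\gamma\in\T$, for then $\T=\Theta$. The relation we use is the factorization of \cite[Section 3.2]{factor}, with each puncture replaced by $k$ punctures.

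Let $(a_1,a_2,a_3,a_4)$ be a $(k,k,k,k)$-chain, and work modulo $P^{-1}(\T)$. Put $\hat a_i=a_iz$. We have $o(k)=o(3k)=o(5k)=2$, and $a_1a_2a_i$ is a $3k$-loop for $i=3,4$. So \eqref{eq:push} gives
\[ \hat a_i^2=1 \quad (1\leq i\leq 4), \qquad (\hat a_1\hat a_2\hat a_i)^2=z^4 \quad (i=3,4). \]
Each of $\hat a_3$ and $\hat a_4$ therefore conjugates $\hat a_1\hat a_2$ to $z^4(\hat a_1\hat a_2)^{-1}$. Their product commutes with $\hat a_1\hat a_2$, and so $P([a_1a_2,a_3a_4])\in\T$. Since $(a_1a_2,a_3a_4)$ is a $(d,d)$-chain, $\gamma\in\T$.

\subsection{The obstruction in odd order}

Let $d$ be odd and $n\geq 3d$. Let $\mathcal C$ be the set of homomorphisms $\rho : F_n\to\GL_3(\mathbb C)$ that send each $x_i$ to an upper triangular matrix with diagonal $(\zeta^2,\zeta,1)$. The braid group acts on $\mathcal C$ by precomposition. If $d\nmid k$, then $\rho(c_k)$ has the three distinct eigenvalues $\zeta^{2k},\zeta^k,1$, because $d$ is odd. So $\rho(c_k)^{o(k)}=I$, and $T_k^{o(k)}$ fixes $\rho$. Thus $\T$ acts trivially on $\mathcal C$.

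Let $y=x_1\cdots x_d$ and $y'=x_{d+1}\cdots x_{2d}$, and let $\delta$ be the diagonal matrix with entries $\zeta^2,\zeta,1$. Write $E_{ij}$ for the matrix units. Define $\rho\in\mathcal C$ by
\[ \rho(x_d)=\delta(I+E_{12}), \qquad \rho(x_{2d})=\delta(I+E_{23}), \qquad \rho(x_i)=\delta \ \text{ otherwise}. \]
Then $\rho([y,y'])=I+E_{13}$ and $\rho(y_b)=I$. So the braid $P([y,y'])^s$ replaces $\rho(x_n)=\delta$ by its conjugate under $I+sE_{13}$. This differs from $\delta$ for every $s\neq 0$, since $\zeta^2\neq 1$. Hence $P([y,y'])$ is an element of infinite order in $\ker\beta/\T$. This completes the proof of Theorem~\ref{thm:parity}. \qed

\subsection{The size of the index}

Let $d$ and $n$ be as in Theorem~\ref{thm:index}, so that $p=1$ and $\T=\Theta$. Let $\chi$ be the quadratic character of $\Q(\sqrt\ell)$. It is even and primitive of conductor $d$. By \eqref{eq:fourier} and the evaluation of Gauss sums, for all $k$ we have
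\[ \sum_{j\in J}\chi(j)\varphi(kj/d)=\chi(k)S, \qquad\text{where } S=\frac{\sqrt d\,L(2,\chi)}{2\pi^2}. \]
Define
\[ \psi=\sum_{j\in J}\chi(j)\Bigl(r_j-\frac{j^2}{2d^2}\wri\Bigr). \]
It restricts to a conjugation invariant homomorphism $\ker\beta\to\R$. By \eqref{eq:rot} we have $\psi(T_k)=(k-\chi(k))S/2$. The integer $o(k)(k-\chi(k))$ is always divisible by $d$. So $\psi(\T)\subseteq C\Z$, where $C=dS/2$. Since $L(2,\chi)\geq 2-\pi^2/8$ and $d\geq 28$, we have
\[ C>d^{3/2}/52>2. \]

We claim that every finite-index subgroup $H$ of $B_n$ containing $\T$ contains an element $h\in\ker\beta$ with $\psi(h)=2$. We use the following theorem.
\begin{itemize}
\item (Deligne \cite{deligne}.) Let $F$ be a totally real number field of degree $s$ and let $g\geq 2$. Let $\widetilde\Lambda$ be the preimage of an arithmetic subgroup of $\Sp_{2g}(F)$ in the universal cover of $\Sp_{2g}(\R)^s$. Every finite-index subgroup of $\widetilde\Lambda$ contains the subgroup $2\Z^s$ of the fundamental group $\Z^s$.
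\end{itemize}
Let $\widetilde H$ be the image of $H\cap\ker(\wri)$ in the product of the groups $\widetilde U$ for $\theta=j/d$, $j\in J$. By Venkataramana's theorem, it projects onto an arithmetic subgroup of $\SU(V_n)$. By Lemma~\ref{lem:indep}, it meets the central subgroup $\Z^J$ in a subgroup of finite index. So it has finite index in the preimage of that arithmetic subgroup.

The form on $V_n\otimes\Q$ has Witt index at least two, and hence $\SU(V_n)$ contains $\Sp_4$ over $F=\Q(\zeta)\cap\R$. At each real place the maximal compact subgroup $U(2)$ of $\Sp_4(\R)$ acts on a negative plane by its standard representation or the conjugate. So $\widetilde U$ restricts to the universal cover of $\Sp_4(\R)$. Deligne's theorem now gives $2\Z^J\subseteq\widetilde H$. In particular there is an $h\in H\cap\ker\beta$ with $\wri(h)=0$, $r_1(h)=2$, and $r_j(h)=0$ for $j\neq 1$. This proves the claim.

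The image of $h$ in $K$ has order at least $C/2$, which exceeds both $1$ and $d^{3/2}/104$. This gives the bound on the index. It also shows that every finite-index subgroup of $B_n/\T$ meets $K$ nontrivially. Since $K$ is finite by Theorem~\ref{thm:main}, the group $B_n/\T$ is not residually finite. This completes the proof of Theorem~\ref{thm:index}. \qed

\end{document}
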